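\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\La}{\Lambda}
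\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\dpath}{d_{\mathrm{path}}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}

\begin{document}

\title[Tightness of metrics for critical percolation on $\Z^3$]{Tightness of the chemical distance and the effective resistance for critical percolation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider critical Bernoulli bond percolation on $\Z^3$, and normalize the chemical distance and the effective resistance by their medians across an annulus. We show that large clusters, equipped with either metric, are tight in the spatial Gromov--Hausdorff--Prokhorov topology, and that no subsequential limit degenerates. Both metrics are bi-H\"older equivalent to the metric given by the smallest diameter of a connecting path, and their upper tails are superpolynomial. It follows that the simple random walk on a large cluster has non-trivial continuous subsequential scaling limits, and that its time scale is the product of volume and resistance. The proofs start from the one-arm and two-point estimates of Guo, Li and Zeng and from a connection inequality of Feng.
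\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

In Bernoulli bond percolation on $\Z^d$, each edge is open with probability $p$, independently of the others. At the critical value $p_c$ the large open clusters are fractal, and two metrics describe them from the inside. The \emph{chemical distance} between two vertices is the length of the shortest open path joining them. The \emph{effective resistance} is obtained by viewing each open edge as a unit resistor. Together with the volume, it governs the simple random walk on the cluster, which de Gennes \cite{dG76} called the ant in the labyrinth. A basic problem is to show that these objects have scaling limits.

Scaling limits are now known for site percolation on the triangular lattice \cite{DMMY26} and in high dimensions \cite{HD26}. The first case relies on planar duality and conformal invariance, and the second on the tree-like structure of the clusters. Neither is available in dimension three, where even the finiteness of the critical clusters was proved only in 2026. Since then, Feng \cite{Fen26} has shown that the one-arm probability decays polynomially, and Guo, Li and Zeng \cite{GLZ26} have obtained its quasi-multiplicativity and the order of the volume of a large cluster. These results concern connectivity and mass. They do not say whether distances and resistances inside a large cluster have a typical order.

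Here we prove that they do. There is one length scale and one resistance scale for each Euclidean scale, and it applies to all macroscopic connections at once. As a consequence, the clusters of critical percolation on $\Z^3$ and the random walks on them have non-degenerate scaling limits along subsequences.

\subsection{The metrics}\label{se:metrics}

Let $\p$ be critical bond percolation on $\Z^3$ and let $\omega$ be the configuration. We write $|\cdot|$ for the supremum norm, which is also used for diameters, and set
\[
\La(z,r)=\{x\in\Z^3:|x-z|\le r\},\qquad \partial\La(z,r)=\{x\in\Z^3:|x-z|=\lfloor r\rfloor\},\qquad \La_r=\La(0,r).
\]
An edge is \emph{in} a set if both its endpoints are. We put
\[
\pi(r)=\p[0\lra\partial\La_r],\qquad W(r,R)=\p[\La_r\lra\partial\La_R],\qquad M(r)=r^3\pi(r).
\]

The two metrics can be handled together. For a finite graph $H$ and a function $v$ on its vertices, let
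\[
\CE^{\ch}_H(v)=\max_{xy\in H}|v(x)-v(y)|,\qquad \CE^{\res}_H(v)=\sum_{xy\in H}|v(x)-v(y)|^2,
\]
where $xy$ runs over the edges. For disjoint non-empty vertex sets $U,U'$, define
\begin{equation}\label{eq:def}
D_H(U,U')^{-1}=\min\{\CE_H(v): v=0\text{ on }U,\ v=1\text{ on }U'\}.
\end{equation}
We call a minimizer with values in $[0,1]$ an \emph{optimal potential}. The choice $\CE=\CE^\ch$ gives the graph distance $D^\ch$, and $\CE=\CE^\res$ gives the effective resistance $D^\res$. A statement without a superscript is made for both.

We write $D_\La$ when $H$ consists of the vertices of a box $\La$ and the open edges in it. We write $D(x,y)$ when $H$ is the open cluster of $x$ and $y$. Our normalizing constants are
\[
m_n=\text{the smallest median of $D_{\La_{2n}}(\La_n,\partial\La_{2n})$ conditionally on $\La_n\lra\partial\La_{2n}$.}
\]
Vertices that are close in $\Z^3$ may be far apart in their cluster. As in \cite{AMY25}, we therefore compare $D$ with
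\[
\dpath(x,y)=\min\{\operatorname{diam}\gamma:\gamma\text{ is an open path from $x$ to $y$}\}.
\]

\subsection{Topology}\label{se:topology}

A \emph{spatial space} is a tuple $(F,d,\mu,o,\phi)$, where $(F,d)$ is a compact metric space, $\mu$ is a finite Borel measure, $o\in F$, and $\phi\colon F\to\R^3$ is continuous. We use the spatial Gromov--Hausdorff--Prokhorov topology of \cite{BCK17,Cro18}. A sequence converges in it if the spaces can be embedded isometrically into one compact space so that $F_n\to F$ in the Hausdorff sense, $\mu_n\to\mu$ weakly, $o_n\to o$, and $\phi_n(x_n)\to\phi(x)$ whenever $F_n\ni x_n\to x$.

A metric is a \emph{resistance metric} if its restriction to each finite set is the effective resistance of a connected network on that set \cite{Kig01}. A compact resistance metric space with a finite measure of full support has a canonically associated Markov process; see \cite{Cro18}.

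\subsection{Main results}

Our first result compares all distances and resistances in a box with $m_n$.

\begin{theorem}\label{th:holder}
There exist $\zeta,\gamma>0$ such that the following hold for both $D^\ch$ and $D^\res$.
\begin{enumerate}[(i)]
\item For $1\le r\le n$ we have $c(n/r)^\zeta\le m_n/m_r\le C(n/r)^3$.
\item There are random variables $\Xi_n,\Xi_n'$ such that, for all $x,y\in\La_n$ with $\dpath(x,y)\le n$,
\[
\frac1{\Xi'_n}\left(\frac{\dpath(x,y)}{n}\right)^{\gamma}\le\frac{D(x,y)}{m_n}\le\Xi_n\left(\frac{\dpath(x,y)}{n}\right)^{\zeta}.
\]
Uniformly in $n$ and $\lambda\ge1$, we have $\p[\Xi_n>\lambda]\le C_q\lambda^{-q}$ for every $q$, and $\p[\Xi_n'>\lambda]\le C\lambda^{-c}$.
\end{enumerate}
\end{theorem}

Let $\CC_n$ be the cluster of the origin conditioned on $0\lra\partial\La_n$. Let $\mu_n$ give each of its vertices a mass equal to its degree in $\CC_n$ divided by $M(n)$, and let $\phi_n(x)=x/n$.

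\begin{theorem}\label{th:ghp}
For both $D^\ch$ and $D^\res$, the laws of $(\CC_n,D/m_n,\mu_n,0,\phi_n)$ are tight. For every subsequential limit $(F,d,\mu,o,\phi)$ as $n\to\infty$, the following hold almost surely.
\begin{enumerate}[(i)]
\item The measure $\mu$ has full support and no atoms.
\item The map $\phi$ is H\"older continuous and is not constant on any non-empty open set.
\item The metric $d$ is geodesic if $D=D^\ch$, and is a resistance metric if $D=D^\res$.
\end{enumerate}
\end{theorem}

Let $(Z^n_t)_{t\ge0}$ be the simple random walk on $\CC_n$ started from $0$, interpolated linearly. Let $\sigma_n$ be its hitting time of $\partial\La_n$, and set
\[
\tau_n=M(n)\,m_n^\res .
\]

\begin{theorem}\label{th:walk}
The annealed laws of $(n^{-1}Z^n_{\tau_nt})_{t\ge0}$ are tight in $C([0,\infty),\R^3)$. Along any subsequence for which the spaces of Theorem~\ref{th:ghp} with $D=D^\res$ converge, these laws converge to the annealed law of $(\phi(Z_t))_{t\ge0}$, where $Z$ is the process associated with $(F,d,\mu)$ and started from $o$. The limit is almost surely non-constant. Moreover, the variables $\sigma_n/\tau_n$ are tight in $(0,\infty)$.
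\end{theorem}

The last assertion is the Einstein relation between time, volume and resistance, in a form that does not require exponents to exist. We do not prove that the limits are unique or that $\log m_n/\log n$ converges. The existence of an exponent is open even for $\pi(n)$.

\begin{remark}\label{rm:input}
Our proofs use two results from recent preprints, stated below as Theorems~\ref{th:glz} and~\ref{th:feng}. The proof of Theorem~\ref{th:glz} in \cite{GLZ26} invokes a lower bound on annulus crossings, called Theorem~A there, which its authors defer to a companion paper in preparation. We use only the statement of Theorem~\ref{th:glz} and do not reprove it. A reader who wishes to wait for the companion paper should regard that statement as a hypothesis of Theorems~\ref{th:holder}--\ref{th:walk}.
\end{remark}

\subsection{Relationship with other work}

\subsubsection{Two dimensions}
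Kesten \cite{Kes86} proved that the walk on the incipient infinite cluster is subdiffusive, and Aizenman and Burchard \cite{AB99} proved that the chemical distance is superlinear. Ambrosio, Miller and Yuan \cite{AMY25} proved tightness for approximations of the geodesic and resistance metrics on conformal loop ensemble gaskets. The lattice scaling limit was then obtained by {\DJ}ankovi\'c, Markering, Miller and Yuan \cite{DMMY26}. These two papers are the closest to ours. We take three techniques from \cite{AMY25}: improving a polynomial tail to a superpolynomial one by independence, chaining with respect to $\dpath$, and resampling the configuration to place a given region in series. The way they are carried out there uses intersecting loops and has no analogue in $\Z^3$.

\subsubsection{High dimensions}
Kozma and Nachmias \cite{KNa09} proved the Alexander--Orbach conjecture in high dimensions. Scaling limits for the clusters and the walk are the subject of \cite{BRH26,HD26}. In that regime distances and resistances are of order $n^2$ and many clusters cross an annulus. Our arguments depend on there being few.

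\subsubsection{Three dimensions}
Kozma and Nitzan \cite{KNi24} reduced the absence of percolation at $p_c$ to a connection inequality, which was proved in 2026; see \cite{Ope26} and the account in \cite{Fen26}. The estimates of \cite{GLZ26} are of the type that Borgs, Chayes, Kesten and Spencer \cite{BCKS99} had derived from hypotheses on crossing probabilities. For other models in three dimensions, limits of the intrinsic geometry and of the walk are known for the uniform spanning tree \cite{ACHS21}, and intrinsic exponents for the Brownian trace are studied in \cite{BH26,Shi26}. We know of no earlier tightness result for the intrinsic metrics of critical Bernoulli percolation on $\Z^3$.

\subsection{Proof strategy and outline}

Section~\ref{se:prelim} contains the quoted results and three tools derived from them: clusters can be blocked, they can be isolated from each other near suitable points, and connections can be glued along tubes.

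In Section~\ref{se:upper} we study the largest distance $L_n$ between two vertices connected in $\La_n$. We normalize it by a sequence $a_n$ that is forced to grow polynomially and that dominates a high moment of $L_n$. This gives an a priori polynomial tail, which we improve to a superpolynomial one. The price is that $a_n$ might be much too large. At first we know that it is the true order of $L_n$ only at certain \emph{record} scales, and there only with positive probability.

The main work is to pass from one long connection at a record scale to a lower bound for all connections at all scales. In Section~\ref{se:gates} we extract from a long connection a piece whose ends can be reached from outside, which we call a \emph{gate}. In Section~\ref{se:lower} we tile space by boxes, call a tile \emph{slow} if its centre is far from its boundary for $D$, and delete the centres of a small random fraction of the slow tiles. A gate can be inserted into any pivotal tile at bounded cost. So the deletion is an essential diminishment in the sense of Aizenman and Grimmett \cite{AG91}, with constants that do not depend on the size of the tiles. By the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS05}, it destroys large crossings with high probability. This gives the lower bound, and it also shows that the record scales have bounded ratios.

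Section~\ref{se:tight} adds a lower bound on volumes and proves Theorems~\ref{th:holder} and~\ref{th:ghp}. Theorem~\ref{th:walk} is proved in Section~\ref{se:walk}.

\subsection*{Notation}
The constants $c,C\in(0,\infty)$ may change from line to line and never depend on the scales. We write $f\asymp g$ if $cg\le f\le Cg$. For $n,r\in\N$, we fix a maximal subset $\CN(n,r)$ of $\La_n$ with pairwise distances larger than $r/2$. Every vertex of $\La_n$ is within distance $r/2$ of it, and $|\CN(n,r)|\le C(1+n/r)^3$. We use the Harris and BK inequalities and Russo's formula as in \cite{Gri99}.

\section{Preliminaries}\label{se:prelim}

We state the results that we quote in Section~\ref{se:inputs}. The percolation estimates that follow from them are in Sections~\ref{se:block} and~\ref{se:glue}, and Section~\ref{se:pot} records the properties of $D$ that we need.

\subsection{Quoted results}\label{se:inputs}

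\begin{theorem}[{\cite[Theorem~1.1]{GLZ26}}]\label{th:glz}
There are $0<\alpha\le\alpha'<1$ and $K_0\in\N$ such that, for $1\le r\le R$,
\begin{equation}\label{eq:arm}
c(r/R)^{\alpha'}\le\frac{\pi(R)}{\pi(r)}\asymp W(r,R)\le C(r/R)^{\alpha},
\end{equation}
and such that $\p[0\lra x\text{ in }\La_{K_0n}]\asymp\pi(n)^2$ for $n\ge1$ and $n\le|x|\le2n$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2]{Fen26}}]\label{th:feng}
Consider a finite graph whose edges are open independently, with arbitrary probabilities. Let $X,A,B$ be vertex sets with $X\cap A=\varnothing$. Then
\begin{equation}\label{eq:feng}
\p[X\lra A,\ X\nlra B]\le\p[X\lra A]\,\Big(\max_\gamma\p[\gamma\nlra B]\Big)^{1/3},
\end{equation}
where $\gamma$ runs over the deterministic self-avoiding paths from $X$ to $A$, viewed as vertex sets.
\end{theorem}

The statement in \cite{Fen26} has a single vertex in place of $X$. Ours follows by contracting $X$, which can only decrease $\p[\gamma\nlra B]$. Since $1-(1-u)^{1/3}\ge u/3$, we obtain
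\begin{equation}\label{eq:feng2}
\p[X\lra B]\ge\tfrac13\,\p[X\lra A]\,\min_\gamma\p[\gamma\lra B].
\end{equation}

\begin{theorem}[\cite{OSSS05}]\label{th:osss}
Let $f$ be a $\{0,1\}$-valued function of finitely many independent variables $\xi_i$, each taking finitely many values. Suppose that a randomized algorithm determines $f$ and reads $\xi_i$ with probability $\delta_i$. Then $\operatorname{Var}f\le\sum_i\delta_i\operatorname{Inf}_i$, where $\operatorname{Inf}_i$ is the probability that resampling $\xi_i$ changes $f$.
\end{theorem}

\begin{theorem}[{\cite[Section~7]{Cro18}}]\label{th:croydon}
Suppose that spatial spaces $(F_n,d_n,\mu_n,o_n,\phi_n)$ converge to $(F,d,\mu,o,\phi)$. Suppose that all the metrics are resistance metrics and that all the measures have full support. Let $Z^n$ and $Z$ be the associated processes, started from the roots. Then $\phi_n(Z^n)\to\phi(Z)$ in law for the Skorokhod topology.
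\end{theorem}

Let $A_x(r)=\{x\lra\partial\La(x,r)\}$. We will use the bound
\begin{equation}\label{eq:twoarms}
\p[A_x(r)\cap A_y(r)]\le C\pi(r)\,\pi(|x-y|\wedge r).
\end{equation}
To see it, let $t=|x-y|\wedge r\ge1$. The arms from $x$ and $y$ to distance $t/3$ use disjoint sets of edges. If $t<r/2$, a crossing from $\La(x,2t)$ to $\partial\La(x,r)$ uses a third disjoint set. Now apply \eqref{eq:arm}. Since $\alpha'<1$, we have $\sum_{j\le r}\pi(j)\le Cr\pi(r)$, and hence
\begin{equation}\label{eq:second}
\E\Big[\big(\#\{x\in\La_r:A_x(r)\text{ occurs}\}\big)^2\Big]\le CM(r)^2 .
\end{equation}

\subsection{Blocking and isolation}\label{se:block}

For $r\in\N$, let $N(z,r)$ be the largest number of edge-disjoint open paths from $\La(z,r/2)$ to $\partial\La(z,r)$.

\begin{lemma}\label{le:block}
For each $\epsilon>0$ there is $c(\epsilon)>0$ such that, for all $R\ge1$, with probability at least $c(\epsilon)$ every open cluster meeting $\La_R$ has diameter at most $\epsilon R$. Consequently $\p[N(z,r)\ge k]\le(1-c)^k$ for all $k,r\in\N$.
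\end{lemma}

\begin{proof}
By \eqref{eq:arm} there is $k_0$ with $W(r,k_0r)\le1/2$ for all $r\ge1$. Let $r=\epsilon R/(2k_0)$. If $r\ge1$, cover $\La_R$ by $C(\epsilon)$ boxes $\La(z,r)$. By the Harris inequality, with probability at least $2^{-C(\epsilon)}$ none of them is connected to the corresponding $\partial\La(z,k_0r)$. If $r<1$, close the boundedly many edges touching $\La_R$. The last claim follows from the case $\epsilon=1/3$ and the BK inequality.
\end{proof}

If $H$ is a set of edges, an \emph{$H$-cluster} is a connected component of the graph formed by the open edges of $H$, single vertices included.

\begin{lemma}\label{le:isolate}
Let $H$ be a finite set of edges. Let $\CA$ be a random set of vertices such that, for each $x$, the event $\{x\in\CA\}$ is determined by the $H$-cluster of $x$, viewed as a graph. Let $1\le r\le R$. Outside an event of probability at most $C(r/R)^\alpha\,\E|\CA|$, the following holds for all $x\in\CA$: every $H$-cluster that meets $\La(x,r)$ and does not contain $x$ has diameter less than $R$.
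\end{lemma}

\begin{proof}
We may assume that $R>4r$. Given the $H$-cluster of $x$, the edges not touching it still have the product law. An offending cluster joins $\La(x,r)$ to $\partial\La(x,R/2)$ by such edges, which has conditional probability at most $W(r,R/2)$. Multiply by $\one_{x\in\CA}$, take expectations and sum over $x$.
\end{proof}

\subsection{Gluing along tubes}\label{se:glue}

Set $K=5K_0+2$. The next lemma replaces the fact that crossing paths intersect in the plane. Second moment estimates of this kind along a path appear in \cite{Fen26,GLZ26}.

\begin{lemma}\label{le:hit}
Let $r\in\N$, and let $\gamma,\gamma'\subseteq\La(z,2r)$ be deterministic connected sets of diameter at least $r$. Then $\p[\gamma\lra\gamma'\text{ in }\La(z,Kr)]\ge c$. Also, with probability at least $c$, at least $cM(r)$ vertices are connected to $\gamma$ in $\La(z,Kr)$.
\end{lemma}

\begin{proof}
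We may assume that $r$ is large. Let $k=\lfloor r/10\rfloor$, and choose $x\in\gamma$ and $y\in\gamma'$ with $|x-y|\ge r/2$. Let $I\subseteq\gamma$ contain one vertex at each distance $0,\dots,k$ from $x$. Let $I'$ be either the analogous subset of $\gamma'$ around $y$, or the whole box $\La(y,k)$. Let $V$ be the number of pairs in $I\times I'$ that are connected in $\La(z,Kr)$.

By Theorem~\ref{th:glz}, $\E V\ge c|I||I'|\pi(r)^2$. Let $V_1$ and $V_2$ count the vertices $w$ of $I$ and $I'$, respectively, for which $A_w(k)$ occurs. Then $V\le V_1V_2$, and $V_1,V_2$ are independent. By \eqref{eq:twoarms} we have $\E V_1^2\le C(|I|\pi(r))^2$ and $\E V_2^2\le C(|I'|\pi(r))^2$. So $V\ge\E V/2$ with probability at least $c$, by the Paley--Zygmund inequality.

The first choice of $I'$ gives the first claim. With the second choice, at least $V/V_1$ vertices are connected to $\gamma$. By Markov's inequality we can impose $V_1\le Cr\pi(r)$ and keep a probability bounded below. This gives the second claim.
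\end{proof}

A \emph{chain} of length $k$ is a sequence of boxes $S_i=\La(z_i,r_i)$, $1\le i\le k$, with $r_i\in\N$, $|z_{i+1}-z_i|\le r_i$ and $r_{i+1}/r_i\in[1/2,2]$. Its \emph{ends} are $S_1$ and $S_k$, and its \emph{tube} is $\bigcup_i\La(z_i,Kr_i)$.

\begin{lemma}\label{le:glue}
Let $T$ be the tube of a chain of length $k$. Consider a finite box containing $T$ whose edges are open independently, with probability $p_c$ for the edges in $T$ and with arbitrary probabilities for the others. If $X$ and $Y$ are vertex sets disjoint from $T$, then
\[
\p[X\lra Y]\ge c^k\,\p[X\lra S_1]\,\p[Y\lra S_k].
\]
\end{lemma}

\begin{proof}
Let $\mathcal P_i$ be the family of connected subsets of $\La(z_i,2r_i)$ of diameter at least $r_i$. By Lemma~\ref{le:hit}, any two of its members are connected with probability at least $c$. Every path from $X$ or $Y$ to $S_i$ contains a member of $\mathcal P_i$, and so does $S_{i+1}$. Hence \eqref{eq:feng2} gives
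\[
\p[X\lra S_{i+1}]\ge c\,\p[X\lra S_i],\qquad \p[Y\lra\gamma]\ge c\,\p[Y\lra S_k]\quad\text{for }\gamma\in\mathcal P_k .
\]
One more application of \eqref{eq:feng2}, with $A=S_k$ and $B=Y$, completes the proof.
\end{proof}

\subsection{Potentials}\label{se:pot}

On each component of $H$, the function $D_H$ is a metric bounded by the graph distance \cite[Chapter~2]{LP16}. It is clear from \eqref{eq:def} that $D_H(U,U')$ can only decrease when $H$, $U$ or $U'$ is enlarged. Testing with an indicator function shows that $D_H(U,U')^{-1}$ is at most the number of edges leaving $U$.

\begin{lemma}\label{le:sets}
Let $x\in U$ and $y\in U'$, with $0<D_H(x,y)<\infty$. Suppose that $D_H(x,w)\le D_H(x,y)/16$ for all $w\in U$, and that $D_H(y,w)\le D_H(x,y)/16$ for all $w\in U'$. Then $D_H(U,U')\ge D_H(x,y)/4$.
\end{lemma}

\begin{proof}
Let $v$ be an optimal potential for $(x,y)$. By \eqref{eq:def} and homogeneity, $|v(w)-v(x)|^j\le\CE_H(v)D_H(x,w)\le1/16$ for $w\in U$, where $j=1$ for $\CE^\ch$ and $j=2$ for $\CE^\res$. So $v\le1/4$ on $U$, and likewise $v\ge3/4$ on $U'$. Use $2v-1/2$, truncated to $[0,1]$, as a test function.
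\end{proof}

\section{Upper tail for distances in a box}\label{se:upper}

In this section we introduce the normalization $a_n$ used in the proofs, and show that distances in $\La_n$ rarely exceed it by much. We will see in Section~\ref{se:tight} that $a_n\asymp m_n$.

\subsection{Setup}

For $n\in\N$, let
\[
L(z,n)=\max\{D_{\La(z,2n)}(x,y):x\lra y\text{ in }\La(z,n)\},\qquad L_n=L(0,n).
\]
Set $\beta=\alpha/2$ and $q_0=8/\beta$, and define
\begin{equation}\label{eq:an}
a_n=\max_{1\le r\le n}(n/r)^\beta\,\|L_r\|_{q_0},
\end{equation}
where $\|\cdot\|_q$ is the norm of $L^q(\p)$. Thus $a_r\le(r/n)^\beta a_n$ for $r\le n$. We call $n$ a \emph{record} if $a_n=\|L_n\|_{q_0}$. Any $r$ that attains the maximum in \eqref{eq:an} is a record. (Record scales are used in a similar way for $\pi$ in \cite{GLZ26}.)

\begin{proposition}\label{pr:tail}
For every $q>0$ there is $C_q$ such that $\p[L_n>\lambda a_n]\le C_q\lambda^{-q}$ for all $n\in\N$ and $\lambda\ge1$.
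\end{proposition}

The proof rests on the following chaining bound.

\begin{lemma}\label{le:chain}
For integers $1\le r\le n/2$ we have $L_n\le\sum_{z\in\CN(n,r)}(N(z,r)+1)L(z,r)$.
\end{lemma}

\begin{proof}
Take a self-avoiding open path in $\La_n$ from $x$ to $y$, and set $x_0=x$. Given $x_i\ne y$, choose $z_i\in\CN(n,r)$ with $x_i\in\La(z_i,r/2)$. Let $\Gamma_i$ be the cluster of $x_i$ in $\La(z_i,r)$, and let $x_{i+1}$ be the last vertex of the path in $\Gamma_i$. It comes strictly after $x_i$, and $D_{\La_{2n}}(x_i,x_{i+1})\le L(z_i,r)$.

Unless $x_{i+1}=y$, this vertex lies on $\partial\La(z_i,r)$, so that $\Gamma_i$ joins $\La(z_i,r/2)$ to $\partial\La(z_i,r)$. No pair $(z_i,\Gamma_i)$ occurs twice, because a later $x_j\in\Gamma_i$ would equal $x_{i+1}\notin\La(z_i,r/2)$. So each $z$ is used at most $N(z,r)+1$ times.
\end{proof}

\subsection{Proof of the tail bound}

\begin{proof}[Proof of Proposition~\ref{pr:tail}]
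The claim holds for $q=q_0$ by Markov's inequality. We assume it for some $q\ge q_0$ and prove it for $q+1/10$.

Let $\lambda$ be large, and put $\sigma=\lambda^{1/10}$ and $r=\lfloor n/\sigma\rfloor$. If $r=0$, then $L_n\le C\sigma^3<\lambda a_n$. Otherwise, consider the following events, in which $z,z'$ range over $\CN(n,r)$.
\begin{enumerate}[(a)]
\item Some $N(z,r)$ exceeds $\sigma^{\beta/4}$. By Lemma~\ref{le:block}, the probability of this decays faster than any power of $\lambda$.
\item Some $L(z,r)$ exceeds $\lambda\sigma^{\beta/2}a_r$. This has probability at most $C\lambda^{-q}\sigma^{3-q\beta/2}\le C\lambda^{-q}\sigma^{-1}$.
\item There are $z,z'$ with $|z-z'|>4r$ such that $L(z,r)$ and $L(z',r)$ both exceed $\lambda\sigma^{-4}a_r$. By independence, this has probability at most $C\sigma^6(\lambda\sigma^{-4})^{-2q}=C\lambda^{0.6-1.2q}\le C\lambda^{-q}\sigma^{-1}$.
\end{enumerate}
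If none of them occurs, then only boundedly many $z$ have $L(z,r)>\lambda\sigma^{-4}a_r$. Lemma~\ref{le:chain} then gives
\[
L_n\le C\sigma^{\beta/4}\big(\lambda\sigma^{\beta/2}+\sigma^3\lambda\sigma^{-4}\big)a_r\le C\lambda\sigma^{-\beta/4}a_n,
\]
which is less than $\lambda a_n$ when $\lambda$ is large.
\end{proof}

\begin{corollary}\label{co:upper}
The following hold.
\begin{enumerate}[(i)]
\item For $r\le n$ we have $(n/r)^\beta\le a_n/a_r\le C(n/r)^3$.
\item There is $c_1>0$ such that $\p[L_n\ge a_n/2]\ge c_1$ for every record $n$.
\item For $r\le n/2$ and $\theta>0$ we have $\p[\max_{z\in\CN(n,r)}L(z,2r)>\theta a_n]\le C\theta^{-q_0}(r/n)^5$.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition~\ref{pr:tail} gives $\|L_n\|_{2q_0}\le Ca_n$. For $k>r$, apply Lemma~\ref{le:chain} to $L_k$ with the radius $r\wedge\lfloor k/2\rfloor$. By the Cauchy--Schwarz inequality and Lemma~\ref{le:block}, we get $\|L_k\|_{q_0}\le C(k/r)^3a_r$, and (i) follows. Part (ii) is the Paley--Zygmund inequality for $L_n^{q_0}$. Part (iii) follows from Markov's inequality and a union bound, since $q_0\beta=8$.
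\end{proof}

\section{Gates}\label{se:gates}

At a record scale, some pair of connected vertices is far apart with positive probability. We want to attach other connections to such a pair without creating a shortcut. For this, the two vertices should lie on opposite faces of a box containing the connection, and their distance should stay large when small neighbourhoods of them are contracted. In this section we arrange both.

\subsection{Setup}

\begin{definition}\label{def:gate}
Let $u$ be an integer with $\delta n\le u\le n/(100K)$, and let $b,b'\in\La_{3n/2}$ satisfy $b_1'-b_1\ge10Ku$. Put
\begin{gather*}
S=\La(b,u),\qquad S'=\La(b',u),\qquad U=\La(b,2Ku),\qquad U'=\La(b',2Ku),\\
Q=\{x\in\La_{3n/2}:b_1\le x_1\le b_1'\}.
\end{gather*}
We call $(u,b,b')$ a \emph{$\delta$-gate at scale $n$} if
\begin{equation}\label{eq:gate}
\p\big[S\lra S'\text{ in }Q,\ D_{\La_{2n}}(U,U')\ge\delta a_n\big]\ge\delta .
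\end{equation}
\end{definition}

Given $n_0\in\N$, we say that $n$ is \emph{admissible} if $n=n_0$ or if $n$ is a record larger than $n_0$.

\begin{proposition}\label{pr:gate}
For every sufficiently large $n_0$, there is $\delta>0$ such that every admissible scale has a $\delta$-gate.
\end{proposition}

The \emph{$i$-width} of a path is the difference between the largest and smallest values of the $i$th coordinate on it. The path is an \emph{$i$-bridge} if these values are attained at its two endpoints. We use a version of the decomposition of Hammersley and Welsh \cite{HW62}.

\begin{lemma}\label{le:bridge}
Let $r>0$. Every path can be cut into consecutive pieces so that at most $8$ pieces have diameter at most $r$, and each of the others is an $i$-bridge of $i$-width larger than $r$ for some $i$.
\end{lemma}

\begin{proof}
Fix $i$. If the $i$-width exceeds $r$, cut at a vertex where the $i$th coordinate is smallest and at one where it is largest. The middle piece is a bridge. The first piece ends at an extremum of its $i$th coordinate. If its $i$-width exceeds $r$, cut it at an opposite extremum. This splits off a bridge and leaves an initial piece of the same kind, so we can repeat. Treat the last piece in the same way. We are left with bridges and at most two pieces of $i$-width at most $r$. Apply this procedure for $i=1,2,3$ in turn, each time to the leftover pieces.
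\end{proof}

\subsection{Proof that gates exist}

\begin{proof}[Proof of Proposition~\ref{pr:gate}]
Let $n$ be a large record. We choose small constants $\delta_1,\delta_2,\delta_3$ in this order, and put $r_1=\lfloor\delta_1n\rfloor$, $r_2=\lfloor\delta_2n\rfloor$ and $u=\lfloor\delta_3n\rfloor$.

\textbf{Step 1: a long bridge.} By Corollary~\ref{co:upper}(iii), we can choose $\delta_1\le1/4$ so that, with probability at least $1-c_1/8$, the endpoints of every open path in $\La_n$ of diameter at most $r_1$ are within $D_{\La_{2n}}$-distance $a_n/32$. The number of edge-disjoint open paths in $\La_n$ of diameter larger than $r_1$ is at most $\sum_zN(z,\lfloor r_1/2\rfloor)$, with $z\in\CN(n,\lfloor r_1/2\rfloor)$. So it is at most a constant $k_1$ with probability at least $1-c_1/8$.

Suppose that these two events occur and that $L_n\ge a_n/2$. Apply Lemma~\ref{le:bridge} to a self-avoiding open path in $\La_n$ between two vertices that realize $L_n$. By the triangle inequality, one of the bridges has its endpoints at distance at least $\ell_1=a_n/(4k_1)$. By Corollary~\ref{co:upper}(ii) and symmetry, the following event has probability at least $c_1/4$: there is an open $1$-bridge in $\La_n$, from some $x$ to some $y$, with
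\begin{equation}\label{eq:longbridge}
y_1-x_1>r_1\qquad\text{and}\qquad D_{\La_{2n}}(x,y)\ge\ell_1 .
\end{equation}

\textbf{Step 2: isolating the ends.} Choose $\delta_2\le\delta_1/100$ so that, with probability at least $1-c_1/16$,
\begin{equation}\label{eq:smallL}
L(z,2r_2)\le\ell_1/16\quad\text{for all }z\in\CN(n,r_2).
\end{equation}
For each such $z$, let $\CA_z$ consist of the lexicographically first and last vertices of each cluster in $\La(z,r_2)$ that joins $\La(z,r_2/2)$ to $\partial\La(z,r_2)$. Then $\E|\CA_z|\le C$. Apply Lemma~\ref{le:isolate} with $H$ the set of edges in $\La(z,2r_2)$. We can choose $\delta_3$, with $3Ku\le r_2/4$, so that the following has probability at least $1-c_1/16$. For all $z$ and all $w\in\CA_z$, every cluster in $\La(z,2r_2)$ that meets $\La(w,3Ku)$ and does not contain $w$ has diameter less than $r_2/2$. Such a cluster does not reach $\partial\La(z,2r_2)$, so it is a cluster of the whole configuration. We call it \emph{negligible}.

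With probability at least $c_1/8$, these two events occur and there is a bridge as in \eqref{eq:longbridge}. Choose $z,z'\in\CN(n,r_2)$ within distance $r_2/2$ of $x$ and $y$. Let $\Gamma\subseteq\Gamma_+$ be the clusters of $x$ in $\La(z,r_2)$ and $\La(z,2r_2)$. Define $\Gamma'\subseteq\Gamma'_+$ from $y$ and $z'$ in the same way. Let $w\in\CA_z$ be the first vertex of $\Gamma$, and $w'\in\CA_{z'}$ the last vertex of $\Gamma'$. The union of $\Gamma$, the bridge and $\Gamma'$ joins $w$ to $w'$ within the slab between the planes through these two vertices orthogonal to $e_1$.

Choose $b,b'\in u\Z^3$ with $|b-w|\le u$, $|b'-w'|\le u$, $b_1\le w_1$ and $b'_1\ge w'_1$. Then $S\lra S'$ in $Q$. By \eqref{eq:longbridge}, \eqref{eq:smallL} and Lemma~\ref{le:sets}, we have $D_{\La_{2n}}(\Gamma_+,\Gamma_+')\ge\ell_1/4$. Every vertex of $U\subseteq\La(w,3Ku)$ lies in $\Gamma_+$ or in a negligible cluster, and similarly for $U'$. Change an optimal potential for $(\Gamma_+,\Gamma'_+)$ to $0$ on the negligible clusters meeting $U$, and to $1$ on those meeting $U'$. This does not increase $\CE$, so $D_{\La_{2n}}(U,U')\ge\ell_1/4$.

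\textbf{Step 3: conclusion.} There are at most $C\delta_3^{-6}$ possible pairs $(b,b')$. One of them therefore gives a $\delta$-gate, with $\delta$ independent of $n$. This covers all sufficiently large records.

For $n=n_0\ge100K$, take $u=1$, $b=-ne_1$ and $b'=ne_1$. If the segment from $b$ to $b'$ is open and all other edges in $\La_{2n}$ are closed, then $S\lra S'$ in $Q$ and $D_{\La_{2n}}(U,U')\ge1$. So \eqref{eq:gate} holds here too, after decreasing $\delta$ in a way that depends on $n_0$.
\end{proof}

\section{Lower tail for annulus crossings}\label{se:lower}

This section is devoted to the following counterpart of Proposition~\ref{pr:tail}.

\begin{proposition}\label{pr:lower}
For all $R\in\N$ and $\epsilon>0$,
\[
\p\big[D_{\La_{2R}}(\La_R,\partial\La_{2R})<\epsilon a_R\big]\le C\epsilon^{\alpha/14}.
\]
\end{proposition}

We define a diminished configuration in Section~\ref{se:dim}. In Section~\ref{se:surgery} we show that the diminishment of a tile matters about as often as the tile itself does. This is the central step of the paper. Section~\ref{se:diffineq} turns it into a differential inequality and completes the proof.

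\subsection{Setup}\label{se:dim}

The integer $n_0$, and with it $\delta$, will be fixed in the proof of Lemma~\ref{le:piv}. Let $n$ be admissible, fix a $\delta$-gate at scale $n$, and put
\[
\ell=\delta a_n,\qquad s=100n .
\]
The \emph{tiles} are the boxes $\La(z,s)$ with $z\in2s\Z^3$, and the \emph{core} of such a tile is $\La(z,10n)$. A tile is \emph{slow} if
\[
D_{\La(z,s)}\big(\La(z,10n),\partial\La(z,s)\big)\ge\ell/2 .
\]
Mark each tile with probability $t$, independently of everything else. Let $\omega^t$ be obtained from $\omega$ by closing all edges that touch the core of a marked slow tile.

Assign each edge to one tile containing it. Let $\xi_z$ consist of the mark of the tile $\La(z,s)$ and the states in $\omega$ of the edges assigned to it. The $\xi_z$ are independent. Slowness does not depend on the edges in the boundary of the tile, so $\xi_z$ determines $\omega^t$ on the edges assigned to that tile.

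\begin{lemma}\label{le:cut}
Let $X,Y$ be disjoint vertex sets in a box $\La$. Consider $k\ge1$ slow tiles that are contained in $\La$ and disjoint from $X$.
\begin{enumerate}[(i)]
\item If every open path in $\La$ from $X$ to $Y$ meets one of their cores, then $D_\La(X,Y)\ge\ell/(2k)$.
\item If every such path meets all of their cores, then $D_\La(X,Y)\ge k\ell/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $w$ be equal to $1$ outside the $k$ tiles. On each of them, let it be an optimal potential that is $0$ on the core and $1$ on the boundary. Then $\CE(w)\le2k/\ell$. Let $v=w$ on the vertices connected to $X$ by an open path avoiding the cores, and let $v=0$ elsewhere. Then $v=1$ on $X$ and $v=0$ on $Y$. Along each open edge $v$ varies by no more than $w$ does, so $\CE(v)\le2k/\ell$.

For (ii), carry out this construction for each tile separately. The $k$ resulting functions vary on disjoint sets of open edges. So their average has $\CE\le2/(k\ell)$, for both choices of $\CE$.
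\end{proof}

Fix a tile $\La(z,s)$, an integer $J\ge1$, and vertex sets $X,Y$ disjoint from $\La(z,3^Js)$. All paths are understood to lie in a fixed box containing these sets. Each box $\La(z,3^js)$ is a union of tiles. We define two kinds of events.
\begin{itemize}
\item For $0\le j\le J$, let $\Piv_j(z)$ be the event that, in $\omega^t$ with the edges in $\La(z,3^js)$ removed, $X$ and $Y$ are both connected to $\La(z,3^js)$ but not to each other.
\item Let $\Dec(z)$ be the event that the tile is \emph{decisive}: $X\lra Y$ in $\omega^t$ if this tile is unmarked, and $X\nlra Y$ in $\omega^t$ if it is marked.
\end{itemize}
Note that $\Piv_j(z)\subseteq\Piv_{j+1}(z)$.

\begin{lemma}\label{le:piv}
Let $\eta=3^{-40/\alpha}$. We can choose $n_0$ and $c,C$, independently of $n,z,J,X,Y$, so that
\[
\p[\Piv_0(z)]\le C\,\p[\Dec(z)]+\eta^J\qquad\text{whenever }27^Jt\le c.
\]
\end{lemma}

\subsection{Resampling argument}\label{se:surgery}

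We take $z=0$ and drop it from the notation. Let $\kappa>0$ be small, assume that $n_0\ge K/\kappa^2$, and let $\rho=3^js$ with $0\le j<J$. We call an edge \emph{outer} if it is not in $\La_{2\rho}$.

For each cluster of open outer edges in $\La_{3\rho}$ that joins $\partial\La_{2\rho}$ to $\partial\La_{3\rho}$, take its lexicographically first vertex on $\partial\La_{2\rho}$. Let $\CA$ be the set of these vertices. By Lemma~\ref{le:block} and the BK inequality, $\E|\CA|\le C$. Let $H$ be the set of edges in $\La_{3\rho}$ that are not in $\La_\rho$. Let $G_j$ be the event that
\begin{itemize}
\item no tile contained in $\La_{3\rho}$ but not in $\La_\rho$ is marked, and
\item the conclusion of Lemma~\ref{le:isolate} holds for $H$ and $\CA$, both with $(r,R)=(\kappa\rho,\rho)$ and with $(r,R)=(\kappa^2\rho,\kappa\rho/2)$.
\end{itemize}
Then
\begin{equation}\label{eq:good}
\p[G_j^c]\le27^Jt+C\kappa^\alpha .
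\end{equation}

\begin{lemma}\label{le:surgery}
There is $C_0$, not depending on $\kappa$, $n_0$ or $\delta$, such that if $\kappa$ is small enough and $27^Jt\le1/2$, then
\[
\p[\Piv_j\cap G_j]\le C(\kappa,\delta)\,C_0^{\,j}\,\p[\Dec].
\]
\end{lemma}

We first deduce Lemma~\ref{le:piv}. The summation over scales is that of Kesten's arm separation argument \cite{Kes87}.

\begin{proof}[Proof of Lemma~\ref{le:piv} given Lemma~\ref{le:surgery}]
Let $\eta'=\eta\wedge(2C_0)^{-1}$. By \eqref{eq:good}, we can choose $\kappa$ and $c\le1/2$ so that $\p[G_j^c]\le\eta'$ for all $j<J$. Then fix $n_0\ge K/\kappa^2$ large enough for Proposition~\ref{pr:gate}. This fixes $\delta$.

The events $G_0,\dots,G_{j-1}$ and $\Piv_j\cap G_j$ depend on disjoint sets of edges and marks. Decomposing according to the first $j$ for which $G_j$ occurs, we get
\[
\p[\Piv_0]\le\sum_{j<J}(\eta')^j\,\p[\Piv_j\cap G_j]+(\eta')^J\le2C(\kappa,\delta)\,\p[\Dec]+\eta^J.\qedhere
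\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:surgery}]
We condition throughout on $\omega^t$ on the edges not in $\La_{3\rho}$. The word \emph{open} refers to $\omega^t$ for these edges and to $\omega$ for the edges in $\La_{3\rho}$. The latter edges, and the marks of the tiles in $\La_{3\rho}$, are independent of the conditioning.

The plan is to connect $X$ to $Y$ through two copies of the gate, one on each side of the core, and to block all other connections.

\textbf{Step 1: separating the two arms.} Suppose that $\Piv_j\cap G_j$ occurs. Then there are $x,y\in\CA$ that are connected by open outer edges to $X$ and $Y$, respectively. Their $H$-clusters are distinct and have diameter at least $\rho$, so $|x-y|>\kappa\rho$.

Consider the clusters of the open edges not in $\La_\rho$. One that meets $\La(x,\kappa^2\rho)$ either contains $x$, and then meets $X$, or has diameter less than $\kappa\rho/2$, and then misses $Y\cup\La(y,\kappa^2\rho)$. The same holds with the roles exchanged. Since no cluster meets both $X$ and $Y$, none meets both $X\cup\La(x,\kappa^2\rho)$ and $Y\cup\La(y,\kappa^2\rho)$.

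Let $u'=\lfloor\kappa^2\rho/(4K)\rfloor$, which is at least $25$. Fix a set of $C(\kappa)$ points of $\partial\La_{2\rho}$ that comes within distance $u'$ of every point of $\partial\La_{2\rho}$. For $b_X,b_Y$ in this set with $|b_X-b_Y|\ge\kappa\rho/2$, put
\[
S_X=\La(b_X,u'),\qquad U_X=\La(b_X,3Ku'),
\]
and define $S_Y,U_Y$ in the same way. Let $\CH=\CH(b_X,b_Y)$ be the event that
\begin{itemize}
\item $X\lra S_X$ and $Y\lra S_Y$ by outer edges, and
\item no path of open edges not in $\La_\rho$ joins $X\cup U_X$ to $Y\cup U_Y$.
\end{itemize}
We have shown that $\Piv_j\cap G_j$ is contained in the union of these events. So it suffices to fix $b_X,b_Y$ and prove that
\begin{equation}\label{eq:goal}
\p[\Dec]\ge c(\kappa,\delta)\,C_0^{-j}\,\p[\CH].
\end{equation}

\textbf{Step 2: the tubes.} Translate the sets $Q,S,S',U,U'$ of the gate and the box $\La_{2n}$ by $-50ne_1$, and call the results $Q_1,S_1,S_1',U_1,U_1',B_1$. Translation by $50ne_1$ gives $Q_2,S_2,S'_2,U_2,U_2',B_2$. We construct three chains, with centres rounded to lattice points, and call their tubes $T_0,T_X,T_Y$.
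\begin{itemize}
\item The first chain has radius $u$ and ends $S_1'$ and $S_2$. It runs in the direction $e_1$ to the plane $\{x_1=0\}$, then straight within this plane, and then in the direction $e_1$ again.
\item The second chain starts at $S_1$ with radius $u$. It runs in the direction $-e_1$ to the plane $\{x_1=-s\}$, and within this plane to $-se_1$. There the radius is increased to $\lfloor s/(10K)\rfloor$. The chain then follows the axis to $-\rho e_1$, the box at $-re_1$ having radius $\lfloor r/(10K)\rfloor$. There the radius is decreased to $u'$. The chain continues along the axis to $-\frac54\rho e_1$, along a curve to $\frac78b_X$, and radially to $b_X$, where it ends with $S_X$.
\item The third chain is built in the same way from $S_2'$ to $S_Y$, in the direction $+e_1$.
\end{itemize}
To obtain the two curves, move the pair $(-e_1,e_1)$ at bounded speed on the surface of the unit cube to $(b_X,b_Y)/(2\rho)$, keeping the two points at distance at least $c\kappa$. During this motion, dilate by a factor that grows linearly from $\frac54\rho$ to $\frac74\rho$. The curves have length at most $C\rho$ and stay at distance at least $c\kappa\rho$ from each other. Since $Ku'\le\kappa^2\rho/4$, the three tubes are disjoint when $\kappa$ is small. The total length of the chains is at most $C(\kappa,\delta)+C_1j$, where $C_1$ depends only on $K$.

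Let
\[
\sL=\big(U_X\cup T_X\cup Q_1\cup(T_0\cap\{x_1<0\})\big)\setminus\La_{10n},\quad
\sR=\big(U_Y\cup T_Y\cup Q_2\cup(T_0\cap\{x_1>0\})\big)\setminus\La_{10n}.
\]
Together with the core $\La_{10n}$, these sets cover the tubes. If $\epsilon=\epsilon(\kappa,\delta)$ is small enough, the construction has the following properties.
\begin{enumerate}[(G1)]
\item The distance between $\sL$ and $\sR$ exceeds $\epsilon s$, and the distance between their parts outside $\La_\rho$ exceeds $\epsilon\rho$. A point $x$ of one of them with $2s<|x|\le\rho$ is at distance more than $|x|/10$ from the other.
\item The sets $\sL\setminus U_X$ and $\sR\setminus U_Y$ lie in $\La_{(2-2\epsilon)\rho}$.
\item The $\epsilon s$-neighbourhood of $Q_i$ lies in $B_i$ and meets the tubes only within $U_i\cup U_i'$. Moreover, $T_0$ misses $U_1\cup U_2'$, and $T_X\cup T_Y$ misses $U_1'\cup U_2$.
\item The distance from $T_0\cup\La_{10n}$ to $T_X\cup T_Y\cup\partial\La_s$ exceeds $\epsilon s$.
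\end{enumerate}

\textbf{Step 3: the blocking events.} A \emph{tube edge} is an edge in one of the tubes. A \emph{free edge} is an edge in $\La_{2\rho}$ that is not a tube edge and is not in $Q_1$ or $Q_2$. A \emph{free cluster} is a cluster of open free edges, possibly a single vertex. Consider the following decreasing events, none of which depends on the tube edges.
\begin{itemize}
\item $\CD_\out$: no path of open non-tube edges not in $\La_\rho$ joins $X\cup U_X$ to $Y\cup U_Y$.
\item $\CD_i$, for $i=1,2$: we have $D(U_i,U_i')\ge\ell$ in the graph of open non-tube edges in $B_i$.
\item $\CS$: all free clusters have diameter at most $\epsilon\rho$; those meeting $\La_{2s}$ have diameter at most $\epsilon s$; and for $s\le r\le\rho$, those meeting $\La_r$ have diameter at most $r/10$.
\end{itemize}
Apply Lemma~\ref{le:block} with parameter $\epsilon/2$ at the radii $2s$ and $2\rho$, and with parameter $1/30$ at the radii $s,3s,\dots,\rho$. By the Harris inequality,
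\begin{equation}\label{eq:S}
\p[\CS]\ge c(\kappa,\delta)\,c_2^{\,j},
\end{equation}
where $c_2$ does not depend on $\kappa$, $n_0$ or $\delta$. Let $\CD=\CD_\out\cap\CD_1\cap\CD_2\cap\CS$. We claim that on $\CD$, whatever the states of the tube edges, the central tile is slow and every open path from $X$ to $Y$ meets its core.

For slowness, let $v_1,v_2$ be optimal potentials for the events $\CD_1,\CD_2$, equal to $0$ on $U_1'$ and $U_2$ and to $1$ on $U_1$ and $U_2'$. Let $v=v_i$ on the free clusters meeting $Q_i$. Let $v=0$ on the other free clusters that meet $T_0\cup\La_{10n}$, and let $v=1$ elsewhere. By (G3) and (G4), $v=0$ on $T_0\cup\La_{10n}$ and $v=1$ on $T_X\cup T_Y\cup\partial\La_s$. So $v$ does not vary along tube edges. Along any other open edge in $\La_s$, either $v$ does not vary, or the edge is in some $B_i$ and $v=v_i$ at both endpoints. Hence $\CE(v)\le2/\ell$, and the tile is slow.

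Next, suppose that an open path from $X$ to $Y$ avoids the core. Take a minimal subpath from $X\cup\sL$ to $Y\cup\sR$. Each of its edges is either free or an outer non-tube edge. They are not all free, by (G1) and $\CS$. So each maximal stretch of free edges in the subpath meets $\partial\La_{2\rho}$, and stays within distance $\epsilon\rho$ of it. Thus the subpath avoids $\La_\rho$, and by (G2) it joins $X\cup U_X$ to $Y\cup U_Y$. This contradicts $\CD_\out$ and proves the claim.

With probability at least $1/2$, independently of $\omega$, no other tile in $\La_{3\rho}$ is marked. By the claim,
\begin{equation}\label{eq:dec}
\p[\Dec]\ge\tfrac12\,\p[\CD\cap\{X\lra Y\}].
\end{equation}

\textbf{Step 4: gluing.} Let $\mathcal F$ be the $\sigma$-algebra generated by the non-tube edges, and put
\[
g_X=\p[X\lra S_X\text{ by outer edges}\mid\mathcal F],\qquad g_i=\p[S_i\lra S_i'\text{ in }Q_i\mid\mathcal F],
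\]
with $g_Y$ defined like $g_X$. Conditionally on $\mathcal F$, we apply Lemma~\ref{le:glue} three times: to the sets $X,Y$ along $T_X$, to the sets $S_1,Y$ along $T_0$, and to the sets $S_2,Y$ along $T_Y$. This gives
\begin{equation}\label{eq:three}
\p[X\lra Y\mid\mathcal F]\ge c^{C(\kappa,\delta)+C_1j}\,g_X\,g_1\,g_2\,g_Y .
\end{equation}

Now condition on the non-tube edges that are not free. This determines $g_X,g_Y,g_1,g_2$. The four events defining $\CD$ are decreasing in the free edges, so the Harris inequality applies to them. The variables $g_X,g_Y$ and the conditional probability of $\CD_\out$ depend only on outer edges. The variable $g_i$ and the conditional probability of $\CD_i$ depend only on edges in $Q_i$. Therefore
\begin{equation}\label{eq:factor}
\E[\one_\CD\,g_Xg_1g_2g_Y]\ge\p[\CS]\;\E[\one_{\CD_\out}g_Xg_Y]\;\E[\one_{\CD_1}g_1]\;\E[\one_{\CD_2}g_2].
\end{equation}
Removing edges can only increase $D$, so $\E[\one_{\CD_i}g_i]\ge\delta$ by \eqref{eq:gate}.

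By (G2), each outer tube edge is in $U_X$ or in $U_Y$. On $\CD_\out$, no open path of outer edges joins $X$ to $U_Y$ or $Y$ to $U_X$. So, given $\mathcal F$, the events defining $g_X$ and $g_Y$ depend only on the tube edges in $U_X$ and in $U_Y$, respectively, and are independent. It follows that $\E[\one_{\CD_\out}g_Xg_Y]\ge\p[\CH]$. Combining this with \eqref{eq:S}--\eqref{eq:factor} gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of the lower tail bound}\label{se:diffineq}

From now on $n_0$ and $\delta$ are fixed, and constants may depend on them.

\begin{lemma}\label{le:growth}
Let $n$ be admissible, let $R\in\N$, and suppose that $\nu=R/(100n)$ is large enough. Then
\begin{gather}
\E L_{2R}\ge c\,\nu^\alpha a_n,\label{eq:growth}\\
\p\big[D_{\La_{2R}}(\La_R,\partial\La_{2R})<c\,\nu^{-3}a_n\big]\le C\nu^{-\alpha/2}.\label{eq:weak}
\end{gather}
\end{lemma}

\begin{proof}
Let $J=\lfloor\frac{\alpha}{10}\log_3\nu\rfloor$ and $t_0=\nu^{-\alpha/2}$. Then $27^Jt_0\le\nu^{-\alpha/5}$ and $\eta^J\le C\nu^{-4}$. In particular, Lemma~\ref{le:piv} applies for $0\le t\le t_0$.

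That lemma says nothing about tiles close to $X$ or $Y$, so we will average over a family of annuli. Put $h=5\cdot3^Js$ and $k=\lfloor R/(4h)\rfloor-1$, so that $k\ge c\nu^{9/10}$. For $1\le i\le k+1$, let
\[
X_i=\La_{R+ih},\qquad Y_i=\partial\La_{2R-ih},\qquad f_i=\one\{X_i\lra Y_i\text{ in }\omega^t\},\qquad F_i(t)=\E f_i .
\]
We have $f_i\le f_{i+1}$. By Lemma~\ref{le:block}, $F_i(t)\le1-c$. By \eqref{eq:arm}, $F_i(0)\ge W(R,2R)\ge c$.

Fix $i\le k$. Call a tile $\La(z,s)$ \emph{inner} if $\La(z,3^Js)$ lies strictly between $X_i$ and $Y_i$. Let $I_i(t)$ be the expected number of inner tiles that are decisive for $X_i,Y_i$. By Russo's formula, $I_i(t)\le-F_i'(t)$.

We apply Theorem~\ref{th:osss} to $f_i$. The variables are the $\xi_z$ of the inner tiles, and one further variable that collects all the other relevant tiles. The influence of an inner $\xi_z$ is at most $\p[\Piv_0(z)]$. Since $f_{i+1}$ depends only on inner tiles, the influence of the further variable is at most $2\p[f_{i+1}=1,f_i=0]=2(F_{i+1}-F_i)$.

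We use the algorithm of \cite{DRT19}. It reads the further variable, chooses an integer $r\in[1.3R,1.7R]$ uniformly, and explores the clusters of $\partial\La_r$ in $\omega^t$. It reads an inner $\xi_z$ only if $\La(z,s)\lra\partial\La_r$ in $\omega$. Given $r$, this has probability at most $C(1+||z|-r|/s)^{-\alpha}$. The average over $r$ is at most $C\nu^{-\alpha}$, because $\alpha<1$. There are at most $C\nu^3$ inner tiles, so Lemma~\ref{le:piv} gives
\[
cF_i(t)\le\operatorname{Var}f_i\le C\nu^{-\alpha}\big(I_i(t)+\nu^{-1}\big)+2\big(F_{i+1}(t)-F_i(t)\big).
\]
Let $\bar F$ and $\bar I$ be the averages over $1\le i\le k$. The last term telescopes, and we obtain
\begin{equation}\label{eq:diffineq}
\bar F(t)\le C\nu^{-\alpha}\bar I(t)+C\nu^{-9/10},\qquad 0\le t\le t_0 .
\end{equation}

At $t=0$, this shows that $I_i(0)\ge c\nu^\alpha$ for some $i$. If $j\ge1$ inner tiles are decisive at $t=0$, then $X_i\lra Y_i$, these tiles are slow, and every open crossing meets all their cores. By Lemma~\ref{le:cut}(ii) in $\La_{4R}$, we then have $L_{2R}\ge j\ell/2$. This proves \eqref{eq:growth}.

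Next, integrate \eqref{eq:diffineq} over $[0,t_0]$. Since $\bar F$ is decreasing and $\int_0^{t_0}\bar I(t)\,dt\le1$, we get
\[
F_1(t_0)\le\bar F(t_0)\le C\nu^{-\alpha}/t_0+C\nu^{-9/10}\le C\nu^{-\alpha/2}.
\]
Suppose that $f_1=0$. Then every open path from $\La_R$ to $\partial\La_{2R}$ meets the core of a slow tile that intersects the closed annulus between $X_1$ and $Y_1$. There are at most $C\nu^3$ such tiles, and they lie in $\La_{2R}\setminus\La_R$. So \eqref{eq:weak} follows from Lemma~\ref{le:cut}(i).
\end{proof}

\begin{lemma}\label{le:dense}
For every $n\ge n_0$ there is an admissible $n_*\in[cn,n]$.
\end{lemma}

\begin{proof}
Let $r$ attain the maximum in \eqref{eq:an}, and put $n_*=r\vee n_0$. Then $n_*$ is admissible and $a_n\le(n/n_*)^\beta a_{n_*}$. If $n/n_*$ is large, then \eqref{eq:growth} with $R=\lfloor n/2\rfloor$ gives
\[
a_n\ge a_{2R}\ge\E L_{2R}\ge c(n/n_*)^\alpha a_{n_*}.
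\]
Since $\beta<\alpha$, the ratio $n/n_*$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
We may assume that $\epsilon$ is small. Let $n=\lfloor\epsilon^{1/7}R\rfloor$.

If $n<n_0$, then $R\le C\epsilon^{-1/7}$ and $\epsilon a_R\le C\epsilon R^3\le C\epsilon^{4/7}$. We always have $D_{\La_{2R}}(\La_R,\partial\La_{2R})\ge cR^{-2}\ge c\epsilon^{2/7}$, so the event is empty.

If $n\ge n_0$, apply \eqref{eq:weak} at the scale $n_*$ given by Lemma~\ref{le:dense}. Here $\nu\asymp\epsilon^{-1/7}$. By Corollary~\ref{co:upper}(i), $c\nu^{-3}a_{n_*}\ge c'\nu^{-6}a_R\ge\epsilon a_R$, and the result follows.
\end{proof}

\section{Proof of tightness}\label{se:tight}

The two tail bounds give Theorem~\ref{th:holder} by a union bound over scales, which we carry out in Section~\ref{se:holder}. Section~\ref{se:volume} shows that every macroscopic piece of a cluster has macroscopic mass. In Section~\ref{se:cond} we pass to the conditioned cluster and prove Theorem~\ref{th:ghp}.

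\subsection{H\"older bounds}\label{se:holder}

\begin{proof}[Proof of Theorem~\ref{th:holder}]
The event $\La_n\lra\partial\La_{2n}$ has probability at least $c$, and on it $D_{\La_{2n}}(\La_n,\partial\La_{2n})\le L_{2n}$. So Propositions~\ref{pr:tail} and~\ref{pr:lower} and Corollary~\ref{co:upper}(i) show that $m_n\asymp a_n$. Set $\zeta=\beta/2$ and $\gamma=3+56/\alpha$. Part (i) now follows from Corollary~\ref{co:upper}(i), and it suffices to prove (ii) with $a_n$ in place of $m_n$.

Below, $r$ ranges over the powers of $2$ in $[1,2n]$ and $z$ ranges over $\CN(n,r)$. Let $x\ne y$ be as in (ii), and write $\rho=\dpath(x,y)$.

For the upper bound, take $r\in[\rho,2\rho)$ and $z$ within distance $r/2$ of $x$. Then $x\lra y$ in $\La(z,2r)$, so $D(x,y)\le L(z,2r)$. We may therefore take $\Xi_n=C\max_{r,z}(n/r)^{\zeta}L(z,2r)/a_n$. For $q\ge q_0$, Proposition~\ref{pr:tail} gives
\[
\p[\Xi_n>\lambda]\le C_q\sum_r(n/r)^3\big(\lambda(n/r)^{\beta/2}\big)^{-q}\le C_q\lambda^{-q}.
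\]

For the lower bound, if $\rho\le4$ we use $D(x,y)\ge1/6\ge cn^{-3}a_n$. Otherwise, take $r$ with $4r<\rho\le8r$ and $z$ within distance $r/2$ of $x$. Then $y$ is not in the cluster of $x$ in $\La(z,2r)$. Take an optimal potential that is $1$ on $\La(z,r)$ and $0$ on $\partial\La(z,2r)$, keep it on that cluster, and replace it by $0$ everywhere else. This shows that
\[
D(x,y)\ge D_{\La(z,2r)}\big(\La(z,r),\partial\La(z,2r)\big).
\]
By Proposition~\ref{pr:lower} and Corollary~\ref{co:upper}(i), the probability that the right side is less than $\lambda^{-1}(r/n)^\gamma a_n$ for some $r$ and $z$ is at most
\[
C\sum_r(n/r)^3\big(\lambda^{-1}(r/n)^{\gamma-3}\big)^{\alpha/14}\le C\lambda^{-\alpha/14}.\qedhere
\]
\end{proof}

\subsection{Volume of crossing clusters}\label{se:volume}

A lower tail for the volume of the cluster of a given vertex is proved in \cite[Theorem~1.2]{GLZ26}, by applying Theorem~\ref{th:feng} to a randomly marked set of vertices. We need a bound for all crossing clusters at once. It follows from the same idea together with Lemma~\ref{le:isolate}.

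\begin{lemma}\label{le:volume}
For each $\theta>0$ there is $\epsilon>0$ such that the following holds for all $n\in\N$. With probability at least $1-\theta$, every cluster in $\La_{2n}$ that joins $\La_{n/2}$ to $\partial\La_n$ has at least $\epsilon M(n)$ vertices.
\end{lemma}

\begin{proof}
It suffices to treat large $n$. Let $\CA$ consist of the lexicographically first vertex in $\La_{n/2}$ of each such cluster. By Lemmas~\ref{le:block} and~\ref{le:isolate}, there is $\kappa\le1/40$ such that the following has probability at least $1-\theta/2$, with $r=\lceil\kappa n\rceil$. For each $x\in\CA$, the cluster of $x$ is the only cluster in $\La_{2n}$ of diameter at least $n/20$ that meets $\La(x,2r)$.

For $z\in\CN(n,r)$, let $X=\La(z,r)$ and $A=\partial\La(z,n/4)$. Let $V$ be the number of vertices outside $\La(z,n/10)$ that are connected to $X$ in $\La_{2n}$. If the event above occurs and $|z-x|\le r/2$ for some $x\in\CA$, then $X\lra A$ and the cluster of $x$ has at least $V$ vertices. Since $\kappa$ is now fixed, it suffices to show that $\p[X\lra A,\,V\le\epsilon M(n)]$ can be made arbitrarily small, uniformly in $z$ and large $n$.

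Add a vertex $g$ to $\La_{2n}$. Join it to each vertex outside $\La(z,n/10)$ by an edge that is open with probability $1-\exp(-1/(\epsilon M(n)))$. By \eqref{eq:feng},
\[
e^{-1}\,\p[X\lra A,\,V\le\epsilon M(n)]\le\p[X\lra A,\,X\nlra g]\le\Big(\max_\gamma\p[\gamma\nlra g]\Big)^{1/3}.
\]
Only paths $\gamma$ that avoid $g$ contribute. Fix $k\in\N$ and let $r'=\lfloor n/(100Kk)\rfloor$. Such a path has vertices $z_1,\dots,z_k$ for which the boxes $\La(z_i,Kr')$ are disjoint and lie in $\La(z,n/4)\setminus\La(z,n/10)$. By Lemma~\ref{le:hit}, in each of these boxes independently, at least $cM(r')\ge c(r'/n)^3M(n)$ vertices are connected to $\gamma$ with probability at least $c$. If $\epsilon$ is small in terms of $k$, it follows that $\p[\gamma\nlra g]\le(1-c/2)^k$. As $k$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The conditioned cluster}\label{se:cond}

The conditioning has probability $\pi(n)\to0$. We remove it by averaging over the position of the root. Let $E$ be an event, and let $E^*$ be the union of its translates by the vectors $x\in\La_n$. By translation invariance, the Cauchy--Schwarz inequality and \eqref{eq:second},
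\begin{equation}\label{eq:transfer}
\p[E\mid0\lra\partial\La_n]\le\frac{1}{|\La_n|\,\pi(n)}\,\E\Big[\one_{E^*}\sum_{x\in\La_n}\one_{A_x(n)}\Big]\le C\,\p[E^*]^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:ghp}]
Fix $k\in\N$ and $\theta>0$, and let $\epsilon$ range over $2^{-3},2^{-4},\dots$. We claim that there are constants $\lambda$ and $\lambda(\epsilon)$, not depending on $n$, with the following property. With probability at least $1-\theta$, every open cluster $\CC\subseteq\La_{2kn}$ with $n\le\operatorname{diam}\CC\le2kn$ satisfies:
\begin{enumerate}[(a)]
\item $\lambda^{-1}(\dpath/n)^\gamma\le D/m_n\le\lambda(\dpath/n)^\zeta$ on $\CC\times\CC$;
\item $|\CC|\le\lambda M(n)$;
\item for each $\epsilon$, the cluster is covered by at most $\lambda(\epsilon)$ subsets of $\dpath$-diameter at most $\epsilon n$, each of which has at least $M(n)/\lambda(\epsilon)$ vertices;
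\item for each $\epsilon\ge1/n$ and each $x\in\CC$, we have $|\CC\cap\La(x,\epsilon n)|\le\lambda\epsilon^{1/4}M(n)$.
\end{enumerate}

Property (a) is Theorem~\ref{th:holder} at the scale $2kn$. For (b), note that $A_x(n/2)$ occurs for every $x\in\CC$, and use Markov's inequality.

For (c), let $r=\lfloor\epsilon n/4\rfloor$. If $r=0$, use single vertices. Otherwise each $x\in\CC$ is within distance $r/2$ of some $z\in\CN(2kn,r)$, and its cluster in $\La(z,2r)$ joins $\La(z,r/2)$ to $\partial\La(z,r)$. These clusters have $\dpath$-diameter at most $4r$. Lemma~\ref{le:block} bounds their number, and Lemma~\ref{le:volume} bounds their sizes from below. So we can choose $\lambda(\epsilon)$ to make the failure probability at most $\theta\epsilon$.

For (d), let $r=\lceil\epsilon n\rceil$. By \eqref{eq:arm}, $M(2r)\le C\epsilon^2M(n)$. Apply \eqref{eq:second} in the boxes $\La(z,2r)$ with $z\in\CN(2kn,r)$. The failure probability is at most $Ck^3\epsilon^{-3}\epsilon^4/(\lambda^2\epsilon^{1/2})$, which is summable over $\epsilon$. This proves the claim.

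By \eqref{eq:arm}, we have $\CC_n\subseteq\La_{kn}$ except with probability $Ck^{-\alpha}$. Properties (a)--(d) are invariant under translation. So \eqref{eq:transfer} shows that $\CC_n$ lies in $\La_{kn}$ and satisfies them, except with probability $Ck^{-\alpha}+C\theta^{1/2}$.

The spaces $(\CC_n,D/m_n,\mu_n,0,\phi_n)$ with these properties have uniformly bounded diameters, masses and covering numbers. By (a), they also satisfy
\[
|\phi_n(x)-\phi_n(y)|\le\dpath(x,y)/n\le(\lambda D(x,y)/m_n)^{1/\gamma}.
\]
By the theorems of Gromov, Prokhorov and Arzel\`a--Ascoli, they form a relatively compact family. This proves tightness. It remains to check (i)--(iii) for a limit of spaces from such a family along a sequence $n\to\infty$.

By (a) and (c), the masses of balls of a given radius are bounded below, so $\mu$ has full support. By (d), $\phi_*\mu$ has no atoms, and hence neither does $\mu$. The H\"older bound above passes to $\phi$. By (a), a ball of a given small radius $\varrho$ contains the $\dpath$-ball of radius $(\varrho/\lambda)^{1/\zeta}n$ with the same centre. Since $\operatorname{diam}\CC_n\ge n$, the image of this ball under $\phi_n$ has diameter bounded below. So $\phi$ is not constant on any ball.

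If $D=D^\ch$, then $m_n\to\infty$ and the graphs have approximate midpoints, so the compact limit is geodesic. If $D=D^\res$, take finitely many distinct points of $F$, approximate them by vertices of $\CC_n$, and reduce the rescaled network to these vertices. The conductance between two of them is at most the reciprocal of their rescaled resistance, so the conductances converge along a subsequence. By \eqref{eq:def}, with test functions in $[0,1]$, the effective resistances converge to those of the limiting network. Hence $d$ is a resistance metric.
\end{proof}

\section{Construction of the limiting process}\label{se:walk}

It remains to pass from the convergence of the resistance spaces to that of the walks.

\begin{proof}[Proof of Theorem~\ref{th:walk}]
Take a subsequence along which the spaces of Theorem~\ref{th:ghp} with $D=D^\res$ converge in law. By Skorokhod's representation theorem, we may assume that they converge almost surely. The limit has a resistance metric and a measure of full support, so Theorem~\ref{th:croydon} applies.

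The metric $D^\res/m_n^\res$ corresponds to the conductance $m_n^\res$ on each open edge. The process associated with this metric and $\mu_n$ is therefore the continuous-time simple random walk with jump rate $M(n)m_n^\res=\tau_n$. Its image under $\phi_n$ converges in law to $\phi(Z)$, almost surely given the spaces, and hence also under the annealed law. The jumps have size $1/n$, so the limit is continuous. Since $\tau_n\to\infty$, the law of large numbers for the jump times gives the same limit for $(n^{-1}Z^n_{\tau_nt})_{t\ge0}$ in $C([0,\infty),\R^3)$. Every subsequence has a further subsequence of this kind, so the annealed laws are tight.

Let $y\in\CC_n\cap\partial\La_n$. By the commute time identity \cite[Chapter~2]{LP16}, the expectation of $\sigma_n/\tau_n$ given $\CC_n$ is at most $\mu_n(\CC_n)\,D^\res(0,y)/m_n^\res$. This is tight by Theorem~\ref{th:ghp}, so $\sigma_n/\tau_n$ is tight in $[0,\infty)$. In particular, every limiting path almost surely reaches the boundary of $[-1,1]^3$, and is non-constant. Finally, tightness in $C([0,\infty),\R^3)$ implies that $\sup_n\p[\sigma_n\le\epsilon\tau_n]\to0$ as $\epsilon\to0$.
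\end{proof}

\end{document}
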